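\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Absence of power-law dilution in the nonlinear Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a wave packet in the discrete Schr\"odinger equation with a random
potential and nonlinearity $\beta|\psi|^{2s}\psi$, where $s$ is a positive
integer. We prove that on the chain, at every strength of disorder and of
nonlinearity, the peak density almost surely stays above
$\exp[-13(s^{-1}\ln t\,\ln\ln t)^{1/2}]$ for all large $t$. The participation
number therefore grows more slowly than any power of time, and the laws
$t^{1/6}$ and $t^{1/5}$ proposed for the number of excited states cannot be
asymptotic. A bound of this kind, with a weaker exponent, was known for chains
without linear hopping. The new ingredient is an estimate on integer
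combinations of Anderson eigenvalues, obtained from a positivity property of the
Toda flow. A second argument gives a sub-power-law bound in every dimension at
strong fixed disorder. We also show that on the chain the second moment can grow
as a power only if spots of high density travel that far, and that for weak
nonlinearity it stays bounded for times longer than any power of $1/\beta$.
\end{abstract}

\maketitle

\section{Introduction}

Disorder localizes linear waves \cite{And}, while nonlinearity lets the localized
modes exchange their norm. The standard model of this competition is
\begin{equation}
i\dot\psi_n=(H\psi)_n+\beta_n|\psi_n|^{2s}\psi_n,\qquad
(H\psi)_n=\varepsilon_n\psi_n+\sum_{n'\sim n}\psi_{n'},\qquad n\in\mathbb Z^d,
\label{model}
\end{equation}
where $n'\sim n$ denotes nearest neighbors and the hopping sets the unit of
energy. We take the $\varepsilon_n$ independent, with a common density bounded by
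$\varrho$ and supported in $[-W,W]$. The power $s$ is a positive integer, and the
$\beta_n$ are real with $|\beta_n|\le\beta$. The usual case is $d=s=1$,
$\beta_n=\beta$. The norm is conserved, so solutions are global, and we set
$\sum_n|\psi_n|^2=1$. The peak density, participation number and second moment are
\begin{equation}
M(t)=\max_n|\psi_n|^2,\qquad
P(t)=\Big(\sum_n|\psi_n|^4\Big)^{-1}\le M(t)^{-2},\qquad
m_2(t)=\sum_n|n|^2|\psi_n|^2 ,
\end{equation}
where $|n|$ is the maximum norm.

{\it The challenge} --- Simulations show subdiffusive spreading
\cite{PS,Flach,GS}. Milovanov and Iomin \cite{MI} argued, by mapping the usual
case onto percolation on a Cayley tree, that spreading sets in at
$\beta_c=1/\ln2$. In their picture the packet covers $\Delta n$ states with
density $1/\Delta n$. As $t\to\infty$ they find $(\Delta n)^2\propto t^{1/3}$ at
the threshold and $(\Delta n)^2\propto t^{2/5}$ in the chaotic regime, the latter
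becoming $t^{2/(2s+3)}$ for general $s$. Basko's perturbative analysis
\cite{Basko} predicts instead that spreading is eventually slower than any power.

For large $\beta$, energy conservation keeps $P$ bounded \cite{Kop}. Otherwise the
rigorous long-time bounds for general initial data concern the vicinity of the
atomic limit. If hopping and nonlinearity are both at most $\epsilon\ll1$, the
packet is confined for times longer than any power of $1/\epsilon$
\cite{WZ,CSZ,CSW}. Mi, Sun, Wang and Zhao \cite{Mi} recently bounded $m_2$ on the
chain up to time $\exp(c\ln^2\epsilon/\ln|\ln\epsilon|)$, and they list fixed
hopping and higher dimensions as open problems. Bourgain and Wang \cite{BW} bounded
$m_2$ by a small power of $t$ when the couplings are small and $\beta_n$ decays as a
power of $|n|$. Removal of the decay condition was announced in Ref.~\cite{CS},
but Ref.~\cite{Mi} regards that problem as open.

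The closest result is due to De Roeck, Giacomin, Hannani and Huveneers
\cite{DGHH}. They proved $M(t)\ge\exp[-2(\ln t)^{3/4}]$ for all large $t$, on
chains that have no linear hopping and whose sites are coupled only through the
nonlinearity. Their theorem does not cover Eq.~(\ref{model}).

The obstacle is that perturbation theory divides by the combinations
$k\cdot\omega=\sum_jk_j\omega_j$ of linear eigenvalues, with integer $k_j$. Without
hopping the $\omega_j$ are independent, but with hopping their joint law is poorly
understood. Fishman, Krivolapov and Soffer \cite{FKS} studied these combinations
outside an exceptional set of potentials, without the quantitative control needed
here. De Roeck, Huveneers and Pro\'sniak \cite{DHP} solved the corresponding problem
for the Klein-Gordon chain, by a method that does not directly extend to
Eq.~(\ref{model}) \cite{Mi}.

{\it The method} --- We show that on a chain the gradient and the Hessian of
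$k\cdot\omega$ with respect to the potential cannot both be small. In higher
dimensions we show, by counting parameters, that a small gradient is very
unlikely. These two estimates are the new part of the work. They imply that a
typical block of the lattice is a barrier for a dilute field. Barriers were used
in Refs.~\cite{BW,WZ}. Our expansion of the current, with its use of time
reversal, follows Refs.~\cite{Huv,DHP,DGHH}, and the idea of trapping the peak
between barriers is that of Ref.~\cite{DGHH}.

{\it Plan and results} --- Put
\begin{equation}
\Phi_1(\tau)=(\tau\ln\tau)^{1/2},\qquad
\Phi_d(\tau)=(\tau^{d+1}\ln\tau)^{1/(d+2)}\quad(d\ge2).
\end{equation}
Section~II treats the chain at arbitrary disorder. The main result,
Theorem~\ref{th1}, is $M(t)\ge\exp[-13s^{-1/2}\Phi_1(\ln t)]$.
Theorem~\ref{th2} says that the dilute part of the field advances by at most a power
of $\ln t$. Section~III proves $M(t)\ge\exp[-C\Phi_d(\ln t)]$ in any dimension at
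strong disorder (Theorem~\ref{th3}). It also bounds $m_2$ for weak nonlinearity at
fixed hopping (Theorem~\ref{th4}).

{\it Before the proofs} --- The theorems concern individual realizations of the
potential. They exclude power-law dilution of the packet. They do not exclude that
a concentrated spot wanders through the lattice, a scenario discussed in
Ref.~\cite{Aubry}. For this reason our all-time bound on $m_2$ at constant
$\beta_n$ is conditional, whereas the bounds on $M$ and $P$ are not.

\section{One-dimensional lattice}

We first fix notation that serves in every dimension. Constants $C$ depend on $d$,
$s$ and the law of the potential, unless stated otherwise. A {\it block} is a set
$\Lambda$ of at most $L$ sites, and $L$ is always assumed large. The restriction
$H_\Lambda$ has eigenvalues $\omega_j$, in increasing order, and real orthonormal
eigenvectors $\phi_j$. Let $x_j$ be a site where $|\phi_j|$ is largest, so that
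$\phi_j(x_j)^2\ge1/L$.

We use three published facts about the linear problem. An interval $I$ contains an
eigenvalue of $H_\Lambda$ with probability at most $C|I|L$ \cite{Wegner}. It
contains two or more with probability at most $C(|I|L)^2$ \cite{Minami}. Finally,
there is $\gamma>0$ such that, uniformly in $\Lambda$,
\begin{equation}
\mathbb E\,\Gamma(n,n')\le Ce^{-\gamma|n-n'|},\qquad
\Gamma(n,n')=\sum_j|\phi_j(n)\phi_j(n')| .
\label{loc}
\end{equation}
For $d=1$ this holds on intervals at every disorder \cite{KS,AW}. For $d\ge2$ it
holds on all finite sets when $\varrho$ is below a constant depending on $d$
\cite{AM,AW}.

Call a block {\it regular} if
\begin{equation}
|\omega_j-\omega_{j'}|\ge g:=L^{-3}\quad(j\ne j'),\qquad
|\phi_j(n)|\le L^4e^{-\gamma|n-x_j|}\quad\text{for all }j,n.
\label{reg}
\end{equation}
This has probability $1-O(1/L)$. For the first condition, cover the spectrum by
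$O(1/g)$ overlapping intervals of length $2g$. For the second, apply Markov's
inequality at level $L^3$ to $\sum_{n,n'}e^{\gamma|n-n'|}\Gamma(n,n')$.
Given $r$ and $\delta$, call a block {\it good} if it is regular and
\begin{equation}
|k\cdot\omega|\ge\delta\qquad\text{for all integer vectors $k$ with }
0<\|k\|_1\le r .
\label{good}
\end{equation}

We also need a bound on propagation. If $w_n\ge0$ changes by at most one between
neighbors, Eq.~(\ref{model}) gives
\begin{equation}
\frac{d}{dt}\|w\psi\|_2\le\|[H,w]\psi\|_2\le2d .
\label{speed}
\end{equation}
Unbounded $w$ are handled by truncation. In particular
$\sqrt{m_2(t)}\le\sqrt{m_2(0)}+2dt$.

\subsection{Assessing the resonances}

Let $\Lambda$ be an interval, with sites numbered from $1$, whose eigenvalues are
separated by at least $g$. Fix a real vector $k$ with $\|k\|_2=1$ and put
\begin{equation}
\Omega=k\cdot\omega,\qquad K=\sum_jk_j\phi_j\phi_j^{T},\qquad a_n=K_{nn}.
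\end{equation}
Then $[H_\Lambda,K]=0$ and $\sum_{n,n'}K_{nn'}^2=1$. Regard $\Omega$ as a function
of the symmetric matrix $H_\Lambda$. By perturbation theory its derivatives in
symmetric directions $X,Y$ are
\begin{equation}
\Omega'(X)=\operatorname{tr}KX,\qquad
\Omega''(X,Y)=\sum_{j\ne j'}\frac{k_j-k_{j'}}{\omega_j-\omega_{j'}}
\langle\phi_j,X\phi_{j'}\rangle\langle\phi_j,Y\phi_{j'}\rangle .
\label{pert}
\end{equation}
Thus $\partial\Omega/\partial\varepsilon_n=a_n$, and
$|\Omega''(X,Y)|\le2g^{-1}\|X\|_{\rm HS}\|Y\|_{\rm HS}$ in the Hilbert-Schmidt norm.

\subsubsection{A positive second derivative}

Let $X=\operatorname{diag}(n)$ be the position operator and define the
antisymmetric matrix $A_{nn'}=\operatorname{sgn}(n'-n)K_{nn'}$. In the direction
$[H_\Lambda,A]$ the denominators in Eq.~(\ref{pert}) cancel, and
\begin{equation}
\Omega''(X,[H_\Lambda,A])=\operatorname{tr}X[K,A]=\operatorname{tr}[X,K]A
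=\sum_{n,n'}|n-n'|K_{nn'}^2\ \ge\ 1-\sum_na_n^2 .
\label{toda}
\end{equation}
The direction $[H_\Lambda,A]$ is that of a Toda flow, and the sign in
Eq.~(\ref{toda}) reflects the known sorting property of such flows \cite{Toda}.

Only the diagonal of $H_\Lambda$ is random, so the identity is useful only if this
direction is nearly diagonal. Write $K=a+U+U^T$, with $a$ diagonal and $U$ strictly
upper triangular. Then $A=K-a-2U^T$, so
\[
[H_\Lambda,A]=-[H_\Lambda,a]-2[H_\Lambda,U^T].
\]
Since $H_\Lambda$ is tridiagonal, the last commutator vanishes above the diagonal.
The left side is symmetric. Hence $[H_\Lambda,A]=D+Y$, where the only nonzero
entries of $D$ and $Y$ are
\begin{equation}
D_{nn}=2(K_{n-1,n}-K_{n,n+1}),\qquad Y_{n,n+1}=Y_{n+1,n}=a_n-a_{n+1}.
\label{split}
\end{equation}
Entries of $K$ outside $\Lambda$ are read as zero. A small gradient therefore makes
the Toda direction nearly diagonal.

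Let $e$ range over the projections onto one or two sites. We claim that
\begin{equation}
|\Omega'(e)|\ge L^{-6}\quad\text{or}\quad|\Omega''(e,e)|\ge L^{-6}
\qquad\text{for some }e .
\label{alt}
\end{equation}
Suppose not. Then $|a_n|<L^{-6}$, so $\|Y\|_{\rm HS}\le3L^{-11/2}$. With
$\|X\|_{\rm HS}\le L^{3/2}$ this gives $|\Omega''(X,Y)|\le6/L$. By polarization,
every $|\partial^2\Omega/\partial\varepsilon_n\partial\varepsilon_{n'}|$ is at most
$\frac32L^{-6}$. With $|D_{nn}|\le4$ this gives $|\Omega''(X,D)|\le6/L^3$. But the
sum of these two terms is at least $1-L^{-11}$ by Eq.~(\ref{toda}). This
contradiction proves Eq.~(\ref{alt}).

\subsubsection{Probability of a small denominator}

Move the potential along a line $H_\Lambda+ze$, starting where all gaps are at
least $g$. Each eigenvalue is analytic for $|z|<g/2$ and moves by at most $|z|$.
By Cauchy's estimates its second and third derivatives are at most $C/g$ and
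$C/g^2$ for $|z|\le g/4$. As $\|k\|_1\le L^{1/2}$, those of $\Omega$ are at most
$L^7$.

Cut the part of each such line that lies in $[-W,W]^\Lambda$ into $O(L^{14})$ pieces
of length at most $L^{-14}$. Suppose a piece contains a point where the gaps are at
least $g$ and one of the inequalities (\ref{alt}) holds for this $e$. The same
derivative then has modulus at least $L^{-6}/2$ on the whole piece. For
$\delta\le1$, the part of the piece where $|\Omega|\le\delta$ therefore has length
at most $CL^6\sqrt\delta$. There are at most $L^2$ directions, and the one or two
energies being varied have bounded joint density. Fubini's theorem gives a total
probability at most $CL^{22}\sqrt\delta$.

A nonzero integer vector has $\|k\|_2\ge1$, and at most $(3L)^r$ of them have
$\|k\|_1\le r$. Summing over these gives the second statement below.

\begin{proposition}\label{pr1}
For an interval of at most $L$ sites, every real $k\ne0$ and $0<\delta\le1$,
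\begin{equation}
\mathbb P\big(\text{all gaps}\ge L^{-3},\ |k\cdot\omega|\le\delta\|k\|_2\big)
\le L^{23}\sqrt\delta .
\end{equation}
If $r\ge50$ and $\delta=L^{-3r}$, the interval is good with probability $1-O(1/L)$.
\end{proposition}

\subsection{Good blocks as barriers}

This subsection is deterministic and holds in any dimension. Let $h(n)$ be an
integer function that changes by at most one between neighbors. On the chain,
$h(n)=n-{\rm const}$. Suppose that $\Lambda=\{|h|\le\ell\}$ is a good block, with
$r=2sN+2\le L$ for an integer $N\ge1$, and $\delta\le1/4$. Put
$\sigma_j=\langle\phi_j,\psi\rangle$ and
\begin{equation}
\mu=\sum_j|\sigma_j|^2,\qquad
u_0=\sum_{h(x_j)>0}|\sigma_j|^2,\qquad
\mathcal N=u_0+\sum_{h(n)>\ell}|\psi_n|^2 .
\end{equation}
Here $\mu$ is the norm in the block and $\mathcal N$ is the norm beyond its middle.
With $\beta_\Lambda=\max_\Lambda|\beta_n|$, call the block {\it cold} when
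\begin{equation}
\beta_\Lambda\mu^s\le\kappa:=\delta^2L^{-2s-11}.
\label{cold}
\end{equation}

The amplitudes obey
\begin{equation}
i\dot\sigma_j=\omega_j\sigma_j+\frac{\partial H_{\rm int}}{\partial\sigma_j^*}
+\langle\phi_j,\zeta\rangle,\qquad
H_{\rm int}=\frac1{s+1}\sum V_{j_1\dots j_{2s+2}}\,
\sigma^*_{j_1}\sigma_{j_2}\cdots\sigma^*_{j_{2s+1}}\sigma_{j_{2s+2}} .
\label{modes}
\end{equation}
The forcing $\zeta_n$ is the sum of $\psi_{n'}$ over neighbors $n'$ outside
$\Lambda$. It splits as $\zeta^++\zeta^-$, supported on the faces $h=\pm\ell$. The
coefficients $V=\sum_n\beta_n\phi_{j_1}(n)\cdots\phi_{j_{2s+2}}(n)$ are real. Let
$\Delta$ be the diameter of the set of centers $x_{j_1},\dots,x_{j_{2s+2}}$.
Applying Eq.~(\ref{reg}) to the two most distant modes gives
\begin{equation}
|V|\le\beta_\Lambda L^9e^{-\gamma\Delta}.
\label{V}
\end{equation}
For a polynomial $F(\sigma,\sigma^*)$ write
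$\dot F=\mathcal L_0F+\mathcal L_1F+\mathcal BF$, according to the three terms in
Eq.~(\ref{modes}).

\subsubsection{The expansion}

We solve successively
\begin{equation}
f_p=\mathcal L_1u_{p-1},\qquad \mathcal L_0u_p=-f_p,\qquad p=1,\dots,N,
\label{rec}
\end{equation}
in homogeneous polynomials of degree $2sp+2$, and set $f_{N+1}=\mathcal L_1u_N$.
The operator $\mathcal L_0$ multiplies $\sigma^\alpha\sigma^{*\alpha'}$ by
$-i(\alpha-\alpha')\cdot\omega$. By Eq.~(\ref{good}) it can be inverted on these
monomials unless $\alpha=\alpha'$.

Monomials with $\alpha=\alpha'$ never occur in $f_p$. To see this, let $\Theta$
exchange $\sigma$ and $\sigma^*$ without changing coefficients. It fixes $u_0$ and
$H_{\rm int}$, and it anticommutes with $\mathcal L_0$ and $\mathcal L_1$. If
$u_{p-1}$ is even under $\Theta$, then $f_p$ is odd and has no such monomial. The
termwise solution $u_p$ is then even again.

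Let $\|F\|$ be the sum of the moduli of the coefficients of $F$, each weighted by
$\exp(\gamma\max|h(x_j)|)$, where the maximum is over the modes in the monomial.
The operator $\mathcal L_1$ replaces one of at most $r\le L$ factors by a sum of at
most $L^{2s+1}$ terms with coefficients $\mp iV$. The weight grows by at most
$e^{\gamma\Delta}$, which Eq.~(\ref{V}) compensates. Hence
\[
\|f_p\|\le\beta_\Lambda L^{2s+11}\|u_{p-1}\|,\qquad\|u_p\|\le\|f_p\|/\delta .
\]

The first step needs a separate bound, because $\|u_0\|$ is large. One obtains
$f_1$ from $H_{\rm int}$ by multiplying each monomial by $i$ times an integer. This
integer is the number of factors $\sigma_j$ minus the number of factors
$\sigma_j^*$ with $h(x_j)>0$. Its modulus is at most $s+1$. It vanishes unless the
monomial has centers in both $\{h>0\}$ and $\{h\le0\}$, and in that case
$\max|h(x_j)|\le\Delta$. So $\|f_1\|\le\beta_\Lambda L^{2s+11}$.

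Since $|\sigma_j|^2\le\mu\le1$, we conclude that in a cold block
\begin{equation}
\|u_p\|\mu^{sp}\le\delta^p,\qquad|u_p|\le\delta^p\mu\quad(1\le p\le N),
\qquad|f_{N+1}|\le\delta^N .
\label{sizes}
\end{equation}

\subsubsection{Leakage through the faces}

Set $Q=\mathcal N+u_1+\dots+u_N$, and let $\Pi$ project on the modes with
$h(x_j)>0$. We have $\mathcal L_0u_0=0$ and
$\mathcal Bu_0=2\operatorname{Im}\langle\psi,\Pi\zeta\rangle$. The norm in
$\{h>\ell\}$ changes at the rate $-2\operatorname{Im}\langle\psi,\zeta^+\rangle$.
Equation~(\ref{rec}) then gives
\[
\dot Q=f_{N+1}+2\operatorname{Im}\langle\psi,\Pi\zeta^--(1-\Pi)\zeta^+\rangle
+\sum_{p=1}^N\mathcal Bu_p .
\]
In the middle term each mode is paired with a face at distance at least $\ell$ from
its center. By Eq.~(\ref{reg}) this term is at most $CL^6e^{-\gamma\ell}$. For the
last term we use
$|\langle\phi_j,\zeta\rangle|\le2dL^5e^{-\gamma\ell}e^{\gamma|h(x_j)|}$. The last
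factor is absorbed by the weight, so
$|\mathcal Bu_p|\le2dL^6e^{-\gamma\ell}\delta^p$. Finally
$|Q-\mathcal N|\le2\delta\mu$ by Eq.~(\ref{sizes}). Integration in time proves the
following.

\begin{proposition}\label{pr2}
If a good block is cold throughout $[t_0,t]$, then
\begin{equation}
|\mathcal N(t)-\mathcal N(t_0)|\le2\delta[\mu(t)+\mu(t_0)]
+(t-t_0)\big(\delta^N+L^7e^{-\gamma\ell}\big).
\end{equation}
\end{proposition}

\subsection{The peak density}

Return to $d=1$. For a large integer $\tau$ choose
\begin{equation}
T=e^\tau,\quad\ell=\lceil\tau\ln\tau\rceil,\quad L=2\ell+1,\quad
N=\big\lceil\sqrt{\tau/(s\ln\tau)}\,\big\rceil,\quad r=2sN+2,\quad\delta=L^{-3r}.
\end{equation}
Then $\delta^N\le T^{-6}$, $L^7e^{-\gamma\ell}\le T^{-6}$, and
$\ln(1/\kappa)=(12+o(1))s^{1/2}\Phi_1(\tau)$. For $0\le t_0\le t\le T$,
Proposition~\ref{pr2} becomes
\begin{equation}
|\mathcal N(t)-\mathcal N(t_0)|\le2\delta[\mu(t)+\mu(t_0)]+2T^{-5}.
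\label{leak}
\end{equation}

Partition the chain into consecutive blocks of $2\ell+1$ sites. They are
independent, and each is good with probability at least $1/2$. The probability that
$[-2T^2,2T^2]$ contains $\tau^2$ consecutive blocks none of which is good is at most
$CT^22^{-\tau^2}$. This is summable in $\tau$. By the Borel-Cantelli lemma, almost
surely there is no such run once $\tau$ is large. Fix a potential with this property.

Put $\theta=L^{-1}(\kappa/\beta)^{1/s}$, so that every block is cold whenever
$M\le\theta$. For large $\tau$ we have $M(0)>\theta$. Suppose $M(t)<\theta$ at some
$t\le T$. Let $t_0$ be the last earlier time at which $M=\theta$, and let $n_0$ be
the position of the peak at that time. By Eq.~(\ref{speed}),
$|n_0|\sqrt\theta\le\sqrt{m_2(0)}+2T$, so $|n_0|\le T^2$.

Take the nearest good block strictly on each side of $n_0$. The two blocks and the
gap between them contain at most $\tau^4$ sites. The quantity
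$\mathcal N_{\rm left}-\mathcal N_{\rm right}$ is at least the norm in the gap and
at most the norm on all these sites. At time $t_0$ it is at least $\theta$. Both
blocks are cold on $[t_0,t]$, so it changes by at most
$8\delta L\theta+4T^{-5}\le\theta/2$. It follows that $M(t)\ge\theta/(2\tau^4)$ for
every $t\le T$.

Now take $\tau=\lceil\ln t\rceil$ and use
$\ln(1/\theta)=(12+o(1))s^{-1/2}\Phi_1(\tau)$. This is our main result.

\begin{theorem}\label{th1}
Let $d=1$. For almost every potential the following holds for every bounded
sequence $\beta_n$ and every initial state with $m_2(0)<\infty$. For all
sufficiently large $t$,
\begin{equation}
M(t)\ge\exp\Big[-13\sqrt{s^{-1}\ln t\,\ln\ln t}\,\Big],\qquad
P(t)\le\exp\Big[26\sqrt{s^{-1}\ln t\,\ln\ln t}\,\Big].
\label{main}
\end{equation}
\end{theorem}

The disorder, $\beta$ and the initial state affect only the time from which
Eq.~(\ref{main}) holds.

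\subsection{The second moment}

Keep the same potential and $\tau=\lceil\ln t\rceil$. Let $\psi(0)$ have finite
support, contained in $|n|\le R$ for an integer $R$. Suppose that all blocks in
$|n|>R$ stay cold up to time $t$. We combine a cascade of barriers with a far-field
estimate, as is done near the atomic limit in Ref.~\cite{Mi}.

If $R>T^2$, Eq.~(\ref{speed}) already gives $\sqrt{m_2(t)}\le R$ for large $t$.
Otherwise there are good blocks $\Lambda_0,\dots,\Lambda_\tau$, ordered from left to
right, in $(R,R']$ with $R'=R+\lfloor\tau^5/4\rfloor$. Let $\nu_p$ be the largest
norm found to the right of $\Lambda_p$ up to time $t$. For $\Lambda_p$ we have
$\mathcal N(0)=\mu(0)=0$ and $\mu\le\nu_{p-1}$. Equation~(\ref{leak}) gives
\begin{equation}
\nu_p\le2\delta\nu_{p-1}+2T^{-5},\qquad\text{hence}\qquad
\nu_\tau\le(2\delta)^\tau+4T^{-5}\le5T^{-5}.
\label{cascade}
\end{equation}
The same holds on the left. Take $w_n=\max(|n|-R'-1,0)$ in Eq.~(\ref{speed}). The
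commutator involves $\psi_n$ only for $|n|>R'$, so $\|w\psi\|_2\le CT^{-3/2}$ up to
time $t$. Therefore $\sqrt{m_2(t)}\le R'+2$. Blocks are cold if either
$|\psi_n|^2\le\theta$ or $|\beta_n|\le\kappa$ throughout, and we arrive at the next
statement.

\begin{theorem}\label{th2}
Let $d=1$ and let $\psi(0)$ have finite support. Almost surely, for all
sufficiently large $t$,
\begin{equation}
\sqrt{m_2(t)}\le R+\ln^5t
\end{equation}
for every integer $R$ such that $\psi(0)$ is supported in $|n|\le R$ and one of the
following holds:

(i) $|\psi_n(t')|^2\le\exp[-13s^{-1/2}\Phi_1(\ln t)]$ for all $|n|>R$ and
$0\le t'\le t$;

(ii) $|\beta_n|\le\exp[-13s^{1/2}\Phi_1(\ln t)]$ for all $|n|>R$.
\end{theorem}

Suppose the packet stays under an envelope $|\psi_n(t)|^2\le{\rm const}\,|n|^{-b}$
with some $b>0$. Then (i) gives
$m_2(t)\le\exp[27b^{-1}s^{-1/2}\Phi_1(\ln t)]$. Any scaling profile
$t^{-\nu}f(n/t^\nu)$ with $xf(x)$ bounded, such as the diffusive profile of
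Ref.~\cite{MI}, lies under such an envelope with $b=1$. A packet that stays below a
multiple of this profile thus has a second moment growing more slowly than any power.

If instead $|\beta_n|\le{\rm const}\,|n|^{-b}$, then (ii) gives
$m_2(t)\le\exp[27b^{-1}s^{1/2}\Phi_1(\ln t)]$ with no assumption on the solution.
For finitely supported data this strengthens the result of Ref.~\cite{BW}: no
coupling has to be small, and the bound is below every power.

\section{Arbitrary lattice dimension}

Let $d\ge2$ and assume Eq.~(\ref{loc}) for all finite sets.
Proposition~\ref{pr2} is unchanged. Equation~(\ref{split}) used the tridiagonal
form of $H_\Lambda$, so Proposition~\ref{pr1} needs a replacement.

We use an elementary bound. Let $F\ne0$ be a polynomial in $p$ of the energies
$\varepsilon_n$, of degree at most two in each, and let $[F]$ be the largest modulus
of its coefficients. Then
\begin{equation}
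\mathbb E|F|^{-1/4}\le C^p[F]^{-1/4},\qquad\text{so}\qquad
\mathbb P(|F|\le y[F])\le C^py^{1/4}.
\label{poly}
\end{equation}
For $p=1$, factor $F$ and apply the Cauchy-Schwarz inequality together with
$\mathbb E|\varepsilon-z|^{-1/2}\le C(1+|z|)^{-1/2}$, valid for complex $z$. For
general $p$, integrate one variable at a time, keeping each time the coefficient
that contains the largest monomial.

\subsection{Lower bound on the eigenfunctions}

We show that, with $C_1=12d+21$ and with probability $1-O(1/L)$,
\begin{equation}
|\phi_j(x)|\ge L^{-C_1}|\phi_j(y)|\qquad
\text{for all $j$ and all neighbors $x,y\in\Lambda$.}
\label{ratio}
\end{equation}

Fix $x\sim y$, a site $z\ne x$ and an energy $E$. Let $\chi$ solve
$(H_\Lambda-E)\chi=0$ away from $z$, with $\chi(z)=1$. It is uniquely defined when
$E$ is not an eigenvalue of $H_{\Lambda\setminus z}$, and it does not depend on
$\varepsilon_z$. Almost surely it is proportional to column $z$ of
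$(H_\Lambda-E)^{-1}$.

Let $S$ consist of $x$ and its neighbors in $\Lambda$. Eliminating the other sites
gives
\[
\chi|_S\propto(\operatorname{diag}\varepsilon_S+B)^{-1}J,
\]
where the matrix $B$ and the vector $J$ do not depend on $\varepsilon_S$. Moreover
$J_x=0$ and $B_{xy'}=1$ for $y'\sim x$. The Wegner bound for $\Lambda\setminus S$
gives $\|B\|\le CL^6$, except with probability $O(L^{-5})$.

If $J=0$ then $\chi(y)=0$. Otherwise, by Cramer's rule, $(\chi(x),\chi(y))$ is
proportional to a pair of determinants $(F_x,F_y)$ with
$|F_y|\le CL^{12d}\|J\|_\infty$. For $y'\sim x$, the coefficient in $F_x$ of the
monomial $\prod_{n\in S\setminus\{x,y'\}}\varepsilon_n$ is $-J_{y'}$. So
$[F_x]\ge\|J\|_\infty$, and Eq.~(\ref{poly}) gives
$|F_x|\ge L^{-20}\|J\|_\infty$, except with probability $O(L^{-5})$.

Let $\mathcal E$ be the set of $E\in[-W-2d,W+2d]$ at which $\chi$ is defined and
$|\chi(x)|<L^{-C_1}|\chi(y)|$. We have shown that its mean length is $O(L^{-5})$,
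and it does not depend on $\varepsilon_z$. Each $E\in\mathcal E$ is an eigenvalue of
$H_\Lambda$ for exactly one value of $\varepsilon_z$, and
$\partial\omega_j/\partial\varepsilon_z=\phi_j(z)^2$. The usual spectral averaging
\cite{AW} therefore gives
\[
\mathbb E\sum_j\phi_j(z)^2\,\mathbf 1[\omega_j\in\mathcal E]
\le\varrho\,\mathbb E|\mathcal E|=O(L^{-5}).
\]

Eigenvalues are almost surely simple. If $\phi_j(z)\ne0$, then $\omega_j$ is not an
eigenvalue of $H_{\Lambda\setminus z}$, and $\phi_j$ is proportional to $\chi$ at
$E=\omega_j$. A failure of Eq.~(\ref{ratio}) has $x\ne x_j$, and for $z=x_j$ it makes
the sum above at least $1/L$. Markov's inequality and a sum over the $O(L^2)$ triples
$(x,y,z)$ prove Eq.~(\ref{ratio}).

\subsection{Assessing the resonances by counting}

Let $2\le r\le L$ and $q=200\cdot16^dr^{d+1}$. Suppose that each site of $\Lambda$
lies in a translate of the cube $\{0,\dots,3q\}^d$ contained in $\Lambda$. Put
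$\lambda=L^{-1-3dqC_1}$ and $\eta=L^{-C_2q}$, with $C_2$ a large constant. We bound
the probability that Eqs.~(\ref{reg}) and (\ref{ratio}) hold and that
\begin{equation}
\Big|\sum_jk_j\phi_j(n)^2\Big|\le\eta\qquad\text{for all }n\in\Lambda
\label{flat}
\end{equation}
for some integer $k$ with $0<\|k\|_1\le r$. The idea is that near a given site the
modes involved are described by $O(rq^{d-1})$ numbers, whereas Eq.~(\ref{flat})
imposes of order $(q/r)^d$ conditions on the potential.

\subsubsection{Freezing the parameters}

Relabel the modes with $k_j\ne0$ as $1,2,\dots$. There are at most $r$ of them.
Choose a cube that contains $x_1$ and use its coordinates. By Eq.~(\ref{ratio}),
$|\phi_1|\ge\lambda$ on the cube. With $e_1$ the first unit vector, write the
eigenvalue equation as
\begin{equation}
v(n+e_1)=(E-\varepsilon_n)v(n)-\sum_{n'\sim n,\ n'\ne n+e_1}v(n').
\label{march}
\end{equation}
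Given $E$ and the values on the layers $n_1=0,1$, this determines $v$ on the region
$G=\{0,\dots,q\}\times\{q,\dots,2q\}^{d-1}$.

Round each $\omega_j$, and the values of each $\phi_j$ on these two layers, to a grid
of mesh $\eta^2$. Call the rounded energies $E_j$ and the resulting solutions $v_j$.
The error on $G$ is at most $C^q\eta^2$. Hence $|E_j-E_{j'}|\ge g/2$ for $j\ne j'$,
and on $G$
\begin{equation}
|v_1(n)|\ge\lambda/2,\qquad|a(n)|\le2\eta,\qquad\text{where }
a(n)=\sum_jk_jv_j(n)^2 .
\label{rounded}
\end{equation}
At most $3r(4q)^{d-1}$ numbers have been rounded. The cube, the list of $k_j$ and
the grid point can therefore be chosen in at most $\eta^{-10r(4q)^{d-1}}$ ways.

Fix one such choice, with $|E_j-E_{j'}|\ge g/2$. Each $v_j(n)$ is now a polynomial in
the potential, affine in every variable. It depends on $\varepsilon_{n'}$ only if
$0<|n-n'|\le n_1-n_1'$.

\subsubsection{Counting the conditions}

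Take the points $b\in G$ whose coordinates are multiples of $2r$, with
$2r\le b_1\le q-2r$. There are at least $(q/4r)^d$ of them. Attach to each the
segment $b,b+e_1,\dots,b+re_1$, and condition on the potential outside all segments.
Let $\mathcal G_b$ be the event
\[
|v_1(b)|\ge\lambda/2,\qquad|a(b+(p+1)e_1)|\le2\eta\quad(0\le p\le r).
\]
Reveal the segments in order of increasing $b_1$. The event $\mathcal G_b$ depends
only on its own segment and on segments with smaller $b_1$. The numbers $v_j(b)$
depend only on the latter.

By Eq.~(\ref{march}), the coefficient of $\varepsilon_b$ in $v_j(b+(p+1)e_1)$ is
$-v_j(b)\pi_p(E_j)$. Here $\pi_p$ is a monic polynomial of degree $p$, the same for
all $j$, with coefficients bounded by $C^r$. For $p\ge1$, the coefficient of
$\varepsilon_{b+pe_1}$ in $\pi_p$ is $-\pi_{p-1}$. Let $\bar\pi_p$ be $\pi_p$ with the
energies of the segment set to zero, and define
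\[
\mathcal I(f)=\sum_jk_jv_j(b)^2f(E_j).
\]
View $a(b+(p+1)e_1)$ as a polynomial in the energies of the segment. Its monomials
$\varepsilon_b^2$ and $\varepsilon_b^2\varepsilon_{b+pe_1}$ have the coefficients
$\mathcal I(\bar\pi_p^2)$ and $-2\mathcal I(\bar\pi_p\bar\pi_{p-1})$.

The polynomials $\bar\pi_p^2$ and $\bar\pi_p\bar\pi_{p-1}$ are monic, and there is one
of each degree from $0$ to $2r$. By triangular elimination,
$f(E)=\prod_{j\ne1}(E-E_j)$ is a combination of them with coefficients at most
$C^{r^2}$. If $|v_1(b)|\ge\lambda/2$, then
$|\mathcal I(f)|\ge(\lambda/2)^2(g/2)^r$. So for some $p$ the polynomial
$a(b+(p+1)e_1)$ has a coefficient of modulus at least $C^{-r^2}\lambda^2g^r$. This
exceeds $\eta^{1/2}$ when $C_2$ is large.

By Eq.~(\ref{poly}), the conditional probability of $\mathcal G_b$ is at most
$C^{r+1}\eta^{1/8}\le\eta^{1/10}$. Equation~(\ref{rounded}) therefore has probability
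at most
\[
\eta^{(q/4r)^d/10}=\eta^{80r(4q)^{d-1}}.
\]
Summing over the frozen choices, we find that Eqs.~(\ref{reg}), (\ref{ratio}) and
(\ref{flat}) hold together with probability at most $\eta$.

When Eq.~(\ref{flat}) fails, some $|\partial(k\cdot\omega)/\partial\varepsilon_n|$
exceeds $\eta$. Repeat the argument of Sec.~II\,A\,2 along coordinate lines, with
pieces of length $\eta L^{-8}$. For each $k$ it bounds the remaining probability of
$|k\cdot\omega|\le\delta$ by $CL^9\delta/\eta^2$. We take $\delta=\eta^3$ and sum over
the at most $(3L)^r$ vectors $k$.

\begin{proposition}\label{pr3}
There is $C_3\ge1$ such that a block with the cube property above is good with
probability $1-O(1/L)$ for $\delta=L^{-C_3r^{d+1}}$.
\end{proposition}

\subsection{The peak density}

Keep $T$, $\ell$ and $r=2sN+2$ as before, take $\delta$ from Proposition~\ref{pr3},
and set
\[
L=\tau^{6d},\qquad N=\big\lceil(\tau/\ln\tau)^{1/(d+2)}\big\rceil .
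\]
Then Eq.~(\ref{leak}) holds again, and $\ln(1/\kappa)\le C\Phi_d(\tau)$.

Around a site $n_0$ consider the disjoint shells $\{|h|\le\ell\}$ with
$h(n)=|n-n_0|-p(2\ell+1)$, $p=1,\dots,\tau^2$. They lie in a cube of at most $L$
sites. They have the cube property because $q=o(\ell)$. By the Borel-Cantelli lemma,
almost surely for large $\tau$ every site with $|n_0|\le T^2$ is surrounded by a good
shell.

Now repeat the trapping argument of Sec.~II\,C, with $1-\mathcal N$ for this shell in
place of $\mathcal N_{\rm left}-\mathcal N_{\rm right}$. It gives
$M(t)\ge\theta/(2L)$ for $t\le T$, which is the following bound.

\begin{theorem}\label{th3}
Let $d\ge2$ and assume Eq.~(\ref{loc}) for all finite sets. There is $C$ such that,
for almost every potential, every bounded sequence $\beta_n$ and every initial state
with $m_2(0)<\infty$,
\begin{equation}
M(t)\ge\exp\Big[-C(\ln t)^{\frac{d+1}{d+2}}(\ln\ln t)^{\frac1{d+2}}\Big]
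\end{equation}
for all sufficiently large $t$.
\end{theorem}

\subsection{Weak nonlinearity at fixed hopping}

Finally let $d\ge1$ and fix a finitely supported $\psi(0)$. We use $L=\tau^{6d}$ also
for $d=1$, which changes only the constant in $\ln(1/\kappa)\le C\Phi_d(\tau)$.
Suppose $\beta\le\kappa$, so that every block is cold at all times.

With probability $1-o(1)$ as $\tau\to\infty$, the cube $\Lambda=\{|n|\le\tau^5\}$ is
good, and there are $\tau+1$ disjoint good shells between the support of $\psi(0)$ and
the radius $\tau^5/2$. For $d=1$ we take good intervals on each side instead. The
cascade (\ref{cascade}) keeps the norm beyond that radius below $10T^{-5}$ up to time
$T$. As in Sec.~II\,D, the exterior of the cube then contributes $o(1)$ to $m_2$.

The forcing on the cube obeys $\|\zeta\|_2\le CT^{-5/2}$. Run the expansion
(\ref{rec}) in the cube, starting from a single action $u_0=|\sigma_j|^2$ and omitting
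the weights. Now $\|u_0\|=1$, so Eq.~(\ref{sizes}) holds again. The terms
$\mathcal Bu_p$, $0\le p\le N$, add up to at most $CrT^{-5/2}$. Each action therefore
changes by at most $4\delta+T^{-1}\le5\delta$ up to time $T$. For $n\in\Lambda$ this
gives
\[
|\psi_n(t)|\le\sum_{n'}\Gamma(n,n')|\psi_{n'}(0)|+L\sqrt{5\delta}.
\]
The last term contributes $o(1)$ to $m_2$. The first does not depend on time, and its
contribution has bounded mean by Eq.~(\ref{loc}) and $\Gamma\le1$. It remains to apply
Markov's inequality and to solve $C\Phi_d(\tau)\le|\ln\beta|$ for $\tau$.

\begin{theorem}\label{th4}
Let $d=1$, or let $d\ge2$ and assume Eq.~(\ref{loc}) for all finite sets. There is
$c>0$ such that, with
\[
\ln T_\beta=c\,\frac{|\ln\beta|^2}{\ln|\ln\beta|}\quad(d=1),\qquad
\ln T_\beta=c\,\Big(\frac{|\ln\beta|^{d+2}}{\ln|\ln\beta|}\Big)^{1/(d+1)}\quad(d\ge2),
\]
every finitely supported initial state satisfies
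\begin{equation}
\limsup_{\beta\to0}\ \mathbb P\Big(\sup_{0\le t\le T_\beta}m_2(t)>Z\Big)\le C'/Z
\qquad\text{for all }Z>0 .
\end{equation}
The constant $C'$ depends on the support of the initial state but not on $Z$.
\end{theorem}

For random potentials and finitely supported data, this answers the two questions of
Ref.~\cite{Mi} recalled in the Introduction.

\section{Summary and Conclusions}

We have proved that a wave packet in the nonlinear Anderson chain cannot dilute as a
power of time. This holds at every strength of disorder and nonlinearity and for every
positive integer $s$. A packet that covers $\Delta n$ states with density of order
$1/\Delta n$ has $\Delta n\le t^{o(1)}$. For such packets the exponents $1/3$, $2/5$ and
$2/(2s+3)$ of Ref.~\cite{MI} can describe only transients, and the asymptotic exponent
is zero at and on both sides of the proposed threshold. Power-law dilution is also
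excluded in every dimension at strong disorder. Table~\ref{tab} compares the bounds
with earlier ones.

\begin{table}[h]
\caption{\label{tab}Rigorous bounds. The last column holds at any disorder for $d=1$
and at strong fixed disorder for $d\ge2$. Its bounds on $m_2$ assume finitely
supported initial data.}
\begin{tabular}{lll}\hline\hline
Quantity & Earlier work & This work\\ \hline
$\ln(1/M)$, $d=1$ & $2(\ln t)^{3/4}$, no linear hopping \cite{DGHH}
 & $13(s^{-1}\ln t\,\ln\ln t)^{1/2}$\\
$\ln(1/M)$, $d\ge2$ & none of order $o(\ln t)$ known to us & $C\Phi_d(\ln t)$\\
$m_2$, decaying $\beta_n$, $d=1$ & small power of $t$, small couplings \cite{BW}
 & $t^{o(1)}$, any couplings\\
$m_2$ bounded for super-polynomial times & $d=1$, hopping and $\beta\to0$ \cite{Mi}
 & any $d$, only $\beta\to0$\\ \hline\hline
\end{tabular}
\end{table}

There is no conflict with the simulations. For $s=1$ the lower bound (\ref{main})
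exceeds $t^{-1/6}$ only when $\ln t/\ln\ln t>78^2$, and we have not located the true
crossover.

Several questions remain open. We have not shown whether $M(t)$ tends to zero at all, or
whether our exponents are optimal. Noninteger $s$ is not covered, since the expansion
needs a polynomial interaction. Finally, an unconditional sub-power-law bound on $m_2$
at constant $\beta_n$ is still missing. On the chain, Theorem~\ref{th2} reduces it to
showing that spots of density $t^{-o(1)}$ do not travel a distance that is a power of $t$.

\begin{thebibliography}{99}

\bibitem{And} P. W. Anderson, Phys. Rev. {\bf 109}, 1492 (1958).

\bibitem{PS} A. S. Pikovsky and D. L. Shepelyansky, Phys. Rev. Lett. {\bf 100}, 094101
(2008).

\bibitem{Flach} S. Flach, D. O. Krimer, and Ch. Skokos, Phys. Rev. Lett. {\bf 102},
024101 (2009).

\bibitem{GS} I. Garc\'ia-Mata and D. L. Shepelyansky, Phys. Rev. E {\bf 79}, 026205
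(2009).

\bibitem{MI} A. V. Milovanov and A. Iomin, {\it A topological approximation of the
nonlinear Anderson model}, arXiv:1406.0665.

\bibitem{Basko} D. M. Basko, Ann. Phys. (N.Y.) {\bf 326}, 1577 (2011).

\bibitem{Kop} G. Kopidakis, S. Komineas, S. Flach, and S. Aubry, Phys. Rev. Lett.
{\bf 100}, 084103 (2008).

\bibitem{WZ} W.-M. Wang and Z. Zhang, J. Stat. Phys. {\bf 134}, 953 (2009).

\bibitem{CSZ} H. Cong, Y. Shi, and Z. Zhang, {\it Long-time Anderson localization for
the nonlinear Schr\"odinger equation revisited}, arXiv:2006.04332.

\bibitem{CSW} H. Cong, Y. Shi, and X. Wu, J. Stat. Phys. {\bf 191} (2024).

\bibitem{Mi} L. Mi, Y. Sun, P. Wang, and J. Zhao, {\it Super power-law long time
dynamical localization for nonlinear disordered Schr\"odinger equation},
arXiv:2612.26818.

\bibitem{BW} J. Bourgain and W.-M. Wang, in {\it Mathematical Aspects of Nonlinear
Dispersive Equations}, Ann. of Math. Stud. {\bf 163} (Princeton University Press,
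2007), p.~21.

\bibitem{CS} H. Cong and Y. Shi, {\it Diffusion bound for the nonlinear Anderson
model}, arXiv:2008.10171.

\bibitem{DGHH} W. De Roeck, L. Giacomin, A. Hannani, and F. Huveneers, {\it Sub-power
law decay of the wave packet maximum in disordered anharmonic chains},
arXiv:2502.02344.

\bibitem{FKS} S. Fishman, Y. Krivolapov, and A. Soffer, {\it On the distribution of
linear combinations of eigenvalues of the Anderson model}, arXiv:0809.0121.

\bibitem{DHP} W. De Roeck, F. Huveneers, and O. A. Pro\'sniak, {\it Long persistence of
localization in a disordered anharmonic chain beyond the atomic limit},
arXiv:2308.11243.

\bibitem{Huv} F. Huveneers, Nonlinearity {\bf 26}, 837 (2013).

\bibitem{Aubry} S. J. Aubry, {\it Diffusion without spreading of a wave packet in
nonlinear random models}, arXiv:2212.05771.

\bibitem{Wegner} F. Wegner, Z. Phys. B {\bf 44}, 9 (1981).

\bibitem{Minami} N. Minami, Commun. Math. Phys. {\bf 177}, 709 (1996).

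\bibitem{KS} H. Kunz and B. Souillard, Commun. Math. Phys. {\bf 78}, 201 (1980).

\bibitem{AW} M. Aizenman and S. Warzel, {\it Random Operators: Disorder Effects on
Quantum Spectra and Dynamics} (American Mathematical Society, Providence, 2015).

\bibitem{AM} M. Aizenman and S. Molchanov, Commun. Math. Phys. {\bf 157}, 245 (1993);
M. Aizenman, Rev. Math. Phys. {\bf 6}, 1163 (1994).

\bibitem{Toda} J. Moser, in {\it Dynamical Systems, Theory and Applications}, Lecture
Notes in Physics {\bf 38} (Springer, Berlin, 1975), p.~467; P. Deift, T. Nanda, and
C. Tomei, SIAM J. Numer. Anal. {\bf 20}, 1 (1983).

\end{thebibliography}

\end{document}
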